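\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\title[Embedding all contact $n$--manifolds]{Embedding all contact $n$--manifolds in a fixed contact manifold of dimension $n+o(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for each odd $n$ a single closed contact manifold of dimension $n+o(n)$ contains every closed contact $n$--manifold. A standard sphere, or any Stein fillable manifold, with this property has dimension at least $2n-7$. There are similar results for stably complex manifolds and, if the target may have boundary, for integral symplectic manifolds. The proofs use embedding calculus, an equivariant form of Miller's splitting of the unitary group, and the nilpotence theorem.
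\end{abstract}

\maketitle

\section{Introduction}

Whitney's theorem \cite{Whitney} places all closed $n$--manifolds inside one closed manifold, the sphere $S^{2n}$. Characteristic classes show that the factor $2$ cannot be lowered as long as the target is a sphere. This argument breaks down when the target has characteristic classes of its own, and Ding, Wang, and Yao \cite{DWY} asked for the least dimension of any closed manifold containing all closed $n$--manifolds. For $n=3$ the answer is $5$, the last step being due to Shiomi \cite{Shiomi}. In \cite{DWY} codimension one is ruled out whenever $n$ is composite and not a power of $2$. This leaves a wide gap between $n+2$ and $2n$.

Here we study the contact version of the problem: {\em How small can a closed contact manifold be if it contains every closed contact $n$--manifold?} All contact structures are co-oriented, and a contact embedding of $(M,\xi)$ in $(W,\xi')$ is an embedding that pulls a contact form for $\xi'$ back to one for $\xi$. Gromov \cite{Gromov} showed that the standard contact $S^{2n+1}$ will do. In dimension $3$, Kasuya \cite{Kasuya} found that the first Chern class obstructs embeddings in $S^5$, but Etnyre and Lekili reached codimension two by changing the target.

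\begin{theorem}[Etnyre--Lekili, 2017 \cite{EL}]\label{thm:EL}
The non-trivial $S^3$--bundle over $S^2$ carries a Stein fillable contact structure that contains every closed contact $3$--manifold, and $S^2\times S^3$ carries an overtwisted one.
\end{theorem}

Since then the existence $h$--principle for contact embeddings, due to Gromov in codimension at least four, has been extended to codimension two by Casals, Pancholi, and Presas \cite{CPP}; see also \cite{HH,PP}. Thus whether one given contact manifold embeds in another is a question of differential topology. These results do not say when infinitely many manifolds fit in one compact target. We know of no earlier construction of such a target that improves on the factor $2$, and for targets like the first one in Theorem~\ref{thm:EL} no improvement is possible.

\begin{proposition}\label{prop:stein}
If every closed contact $n$--manifold contact embeds in a Stein fillable manifold $(W,\xi')$, then $\dim W\geq 2n-7$.
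\end{proposition}

Our main result is that without fillability the factor $2$ drops all the way to $1$.

\begin{theorem}\label{thm:contact}
For every $\epsilon>0$ there is a constant $C$ with the following property. For each odd $n$ there is a closed contact manifold $(W,\xi')$ with
\[
\dim W\leq (1+\epsilon)n+C
\]
into which every closed contact $n$--manifold contact embeds with trivial normal bundle.
\end{theorem}

\begin{remark}
Any contact structure on $W$ in the almost contact class of $\xi'$ works equally well. One can also make the target tight by adding two dimensions, since Bourgeois' contact structure on $W\times T^2$ contains $(W,\xi')$ \cite{Bourgeois} and is tight by a theorem of Avdek and Zhou \cite{AZ}.
\end{remark}

Theorem~\ref{thm:contact} follows from a topological statement. After doubling the target, this statement solves the problem of Ding, Wang, and Yao to leading order for stably complex manifolds.

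\begin{theorem}\label{thm:top}
For every $\epsilon>0$ there is a constant $C$ with the following property. For each $n\geq1$ there are a compact stably complex manifold $W_0$, with
\[
n+4\leq \dim W_0\leq(1+\epsilon)n+C,
\]
and a class $a\in H^2(W_0;\Z)$, such that for every closed stably complex $n$--manifold $M$ and every $b\in H^2(M;\Z)$ there is an embedding $f\colon M\to \operatorname{int}W_0$ with framed normal bundle that induces the given stable complex structure and satisfies $f^*a=b$. Moreover, $W_0$ has the homotopy type of a complex of dimension at most $n+1$.
\end{theorem}

The class $a$ is included for a symplectic application. Tischler \cite{Tischler} and Gromov \cite{Gromov} embedded closed integral symplectic manifolds in complex projective spaces. For the standard torus $T^n$ the projective space must have real dimension at least $2n$, because the normal bundle has $c_{n/2}\neq0$.

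\begin{theorem}\label{thm:symp}
For every $\epsilon>0$ there is a constant $C$ such that, for each even $n$, there is a compact symplectic manifold with boundary, of dimension at most $(1+\epsilon)n+C$, into which every closed symplectic $n$--manifold with integral symplectic class embeds symplectically.
\end{theorem}

Our argument gives no explicit value for $C$, and it uses the complex structure in an essential way, see Remark~\ref{rem:real}. So we do not answer the following.

\begin{question}
What is the order of growth of the optimal codimension in Theorem~\ref{thm:contact}? Does codimension $o(n)$ suffice for all closed smooth $n$--manifolds? Can the target in Theorem~\ref{thm:symp} be closed?
\end{question}

To prove Theorem~\ref{thm:top} we first put all the manifolds in one non-compact manifold $N$. We then enlarge $N$ until its homotopy groups are finitely generated through degree $n+1$, at which point everything can be engulfed in a compact piece. The basic move attaches infinitely many copies of one handlebody to $N$, and it costs six dimensions however complicated the handlebody is. With ordinary handles we would need about one move per degree. The main point is that well chosen handlebodies take care of $L$ degrees in $o(L)$ moves.

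Several ideas are borrowed. Counting the steps needed to build objects from sums of a fixed one is the notion of dimension of Bondal--Van den Bergh \cite{BVdB} and Rouquier \cite{Rouquier}. Kupers \cite{Kupers} used embedding calculus to prove finite generation. Burklund \cite{Burklund} used the nilpotence theorem to prove a sublinear bound of another kind, on the torsion in the stable stems.

\section{Parametrized spectra and spaces of embeddings}

This section fixes our language for parametrized spectra and states the two results from stable homotopy theory that we use. We then discuss thickenings and spaces of embeddings, and finish with the relevant $h$--principles.

\subsection{Parametrized spectra}
A map of spaces is $c$--connected if its homotopy fibers are $(c-1)$--connected. A spectrum is \emph{$t$--connective} if $\pi_i=0$ for $i<t$, and \emph{countable} if its homotopy groups are countable. We write $\Sph$ for the sphere spectrum, $\otimes$ for the smash product, $Y/X$ for the cofiber of a map $X\to Y$, and $\tau_{<t}$, $\tau_{\geq t}$ for Postnikov truncations. A \emph{filtration of $A$ with $g$ layers} is a sequence $0=A_0\to A_1\to\dots\to A_g=A$, the layers being the $A_j/A_{j-1}$.

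Given $r\geq1$ put
\[
\Gamma=U(r)\times U(1),\qquad B=B\Gamma .
\]
A \emph{module} is a module over $\Sph[\Gamma]=\Sigma^\infty_+\Gamma$, or equivalently a spectrum parametrized over $B$. Spectra are regarded as modules with trivial action. A $j$--cell is a copy of $\Sigma^j\Sph[\Gamma]$, and a module is \emph{finite} if it is made of finitely many cells. It has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated. The homotopy groups of $\Sph[\Gamma]$ are finitely generated, and $\pi_0=\Z$. Hence a $t$--connective module of finite type has a cell structure with finitely many cells in each dimension and none below $t$. Also, the group $[G,G']$ of homotopy classes of module maps is finitely generated if $G$ and $G'$ are finite.

For a space $N$ with a map $\ell\colon N\to B$, let $F(N)$ be the induced principal $\Gamma$--bundle, which is the homotopy fiber of $\ell$. Define a module
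\[
X(N)=\operatorname{fib}\big(\Sigma^\infty_+F(N)\to\Sph\big).
\]
The functor $X$ preserves homotopy pushouts. If $F(N)$ is simply connected, Serre's theory of classes shows that $\pi_iN$ is finitely generated for all $i<t$ if and only if $\pi_iX(N)$ is finitely generated for all $i<t$.

\subsection{Two towers}
The first result is an equivariant substitute for Miller's stable splitting of the unitary group \cite{Miller}. Let $\mathcal L(V_0,V_1)$ be the space of linear isometries $V_0\to V_1$. Let $\gamma$ be the tautological bundle on the Grassmannian $\Gr_j(V_0)$, and $s(\gamma)$ its bundle of self-adjoint endomorphisms.

\begin{theorem}[Ullman, 2012 \cite{Ullman}]\label{thm:ullman}
Let $V_0$ and $V_1$ be unitary representations of a compact Lie group, both of dimension $r$. There is a tower of equivariant spectra
\[
\Sigma^\infty_+\mathcal L(V_0,V_1)=Y_r\to Y_{r-1}\to\dots\to Y_0\to Y_{-1}=0
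\]
in which the fiber of $Y_j\to Y_{j-1}$ is the Thom spectrum over $\Gr_j(V_0)$ of the virtual bundle $\Hom(\gamma,V_1)-\Hom(\gamma,V_0)+s(\gamma)$.
\end{theorem}

Notice that this virtual bundle has real rank $j^2$. The second result is a form of the nilpotence theorem \cite{DHS}. A proof is given by Mathew \cite{Mathew}; see also \cite[Appendix B]{BHS}.

\begin{theorem}[Hopkins--Smith]\label{thm:HS}
Fix a prime $p$ and let $J$ be the fiber of the unit $\Sph_{(p)}\to BP$. There is a function $a_p(L)=o(L)$ such that the composite $J^{\otimes a_p(L)}\to\Sph_{(p)}\to\tau_{<L}\Sph_{(p)}$ is null-homotopic.
\end{theorem}

We also use the truncated Brown--Peterson spectrum $BP\langle h\rangle$, taken to be a structured $BP$--algebra as in \cite{HW}. It is complex oriented with homotopy ring $\Z_{(p)}[v_1,\dots,v_h]$, and the fiber of $BP\to BP\langle h\rangle$ is $2(p^{h+1}-1)$--connective.

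\subsection{Thickenings and spaces of embeddings}

\begin{theorem}[Wall, 1966 \cite{Wall}]\label{thm:wall}
Let $K$ be a finite simply connected complex of dimension at most $q$, and $N$ a manifold of dimension $d\geq\max(6,q+3)$. Every $(2q-d+1)$--connected map $K\to N$ is homotopic to a homotopy equivalence onto a compact codimension zero submanifold $H\subset\operatorname{int}N$ with simply connected boundary.
\end{theorem}

We call $H$ a \emph{thickening} of $K$. By Smale's theorem \cite{Smale} it has a handle decomposition with handles of index at most $q$. We also need engulfing, in the smooth form of \cite{CMY}.

\begin{theorem}[Stallings, 1962 \cite{Stallings}]\label{thm:engulf}
Let $N$ be a $d$--manifold without boundary, $U\subset N$ an open set, and $M\subset N$ a closed submanifold of dimension $n\leq d-3$. If the pair $(N,U)$ is $n$--connected, then an isotopy of $N$ carries $M$ into $U$.
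\end{theorem}

Call a homomorphism of abelian groups an \emph{almost isomorphism} if its kernel and cokernel are finitely generated. The point of the next lemma is that it constrains $N$ only in low degrees.

\begin{lemma}\label{lem:calculus}
Let $N$ be a simply connected non-compact $d$--manifold without boundary. Let $H\subset N$ be a compact simply connected codimension zero submanifold with handles of index at most $q\leq d-3$. Suppose $\pi_iN$ is finitely generated for $i\leq 2q-d+6$. Then, with the inclusion as base point,
\[
\pi_i\Emb(H,N)\to\pi_i\Map(H,N)
\]
is an almost isomorphism for $i=3,4$.
\end{lemma}

\begin{proof}
Consider the Taylor tower $\Emb(H,N)\to\dots\to T_2\to T_1$ of embedding calculus \cite{Weiss}. Since $q\leq d-3$, the connectivity of $\Emb(H,N)\to T_k$ tends to infinity with $k$ \cite{GK,GW}. It therefore suffices to show that $\pi_2$, $\pi_3$, and $\pi_4$ are finitely generated for the homotopy fibers of $T_1\to\Map(H,N)$ and of each $T_k\to T_{k-1}$. The first of these is a space of sections over $H$ with fiber $O(d)$, so the claim holds for it.

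For $k\geq2$ the homotopy fiber is a space of sections over the unordered configuration space of $k$ points in $H$, prescribed near the fat diagonal $\Delta$ \cite[Theorem 9.2]{Weiss}. The fiber $\Phi_k$ in which the sections take values is the total homotopy fiber of the cube $S\mapsto\Emb(S,N)$, for $S\subset\{1,\dots,k\}$. The ordered configuration space of $H$ is simply connected. So $\pi_i$ of the section space has a finite filtration by subquotients of the groups
\[
H^j_{\Sigma_k}\big(H^k,\Delta;\pi_{i+j}\Phi_k\big).
\]
If $K\simeq H$ is a finite simplicial complex of dimension at most $q$, then $(H^k,\Delta)$ is equivariantly homotopy equivalent to $(K^k,\Delta)$, a finite relatively free complex of dimension at most $kq$. Thus we only need $\pi_i\Phi_k$ to be finitely generated for $i\leq kq+4$.

Forgetting the last point identifies $\Phi_k$ with the total fiber of the cube $S\mapsto N\setminus S$, where now $S$ runs over the subsets of a set of $k-1$ points. As $N$ is non-compact, $N\setminus S\simeq N\vee\bigvee_S S^{d-1}$, and the maps in the cube collapse spheres. Taking homotopy fibers over $N$ gives the cube $S\mapsto\bigvee_S\Sigma Y$, where $Y=\Sigma^{d-2}(\Omega N_+)$. By the Hilton--Milnor theorem, $\Omega\Phi_k$ is a weak product of spaces $\Omega\Sigma Y^{\wedge u}$ with $u\geq k-1$, finitely many for each $u$.

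Put $e=\max(1,2q-d+6)$. The homology of $\Omega N$ is finitely generated through degree $e-1$. So the homology and homotopy groups of $\Sigma Y^{\wedge u}$ are finitely generated through degree $u(d-2)+e$. This is enough, since
\[
(k-1)(d-2)+e\geq (k-2)(d-2)+2q+4\geq kq+4. \qedhere
\]
\end{proof}

\subsection{Almost contact structures and $h$--principles}\label{sec:h}
Almost contact structures on a real bundle of rank $2m+1$ are sections of an associated bundle with fiber $O(2m+1)/U(m)$. The map from this fiber to $O/U$ is $(2m+1)$--connected. Hence over a complex of dimension at most $2m+1$ every stable complex structure comes from an almost contact structure, and over one of dimension at most $2m$ this structure is unique up to homotopy. Similarly, $O(2m)/U(m)\to O/U$ is $(2m-1)$--connected.

\begin{theorem}[Borman--Eliashberg--Murphy, 2015 \cite{BEM}]\label{thm:BEM}
Every almost contact structure on a closed manifold is homotopic to a contact structure.
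\end{theorem}

\begin{theorem}[Gromov, 1986 \cite{Gromov}; see {\cite[12.1.1, 12.3.1]{EM}}]\label{thm:gromov}
Let $f\colon M\to W$ be an embedding of a closed manifold in codimension at least $4$.
\begin{enumerate}
\item Suppose $M$ and $W$ are contact, and $df$ is homotopic through injective bundle maps to one that pulls back the co-oriented contact hyperplanes of $W$, with their conformal symplectic structure, to those of $M$. Then $f$ is isotopic to a contact embedding.
\item Suppose $M$ and $W$ are symplectic, $f^*[\omega_W]=[\omega_M]$, and $df$ is homotopic through injective bundle maps to one that pulls $\omega_W$ back to $\omega_M$. Then $f$ is isotopic to a symplectic embedding.
\end{enumerate}
\end{theorem}

\section{Short resolutions}

This section is pure homotopy theory. Say that a module is \emph{built from} the list $(G_1,\dots,G_g)$ if it has a filtration with $g$ layers, the $j$th being a sum of at most countably many copies of $G_j$. Our goal is the following.

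\begin{proposition}\label{prop:short}
For every $\epsilon>0$ there are integers $L\geq10$ and $g\leq\epsilon L$ with the following property. For every $r$ there are finite modules $G_1,\dots,G_g$, with cells in dimensions between $-L$ and $L$, such that every countable $0$--connective module $X$ receives a map $A\to X$ that is an isomorphism on $\pi_i$ for $i<L$, with $A$ built from $(G_1,\dots,G_g)$.
\end{proposition}

It is important that $L$ and $g$ do not depend on $r$, and that the list does not depend on $X$. We write $\langle G\rangle_g$ for the class of retracts of modules built from the list $(G,\dots,G)$ with $g$ entries. By adding complementary summands, one sees that an extension of a member of $\langle G\rangle_g$ by a member of $\langle G\rangle_{g'}$ lies in $\langle G\rangle_{g+g'}$.

\subsection{A ring of small homological dimension}
Fix $h\geq1$, put $s=2^h$, and consider the complex oriented ring spectrum
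\[
E=H\Z[1/s!]\times\prod_{p\leq s}BP\langle h\rangle,
\]
with one factor for each prime $p\leq s$. Let $I$ be the fiber of the unit $\Sph\to E$. It is countable and $(-1)$--connective. The next two lemmas say that each stage of the $E$--based Adams tower gains about $2^h$ degrees, but takes only $O(h)$ steps to build. The $p$--local estimate in the first is essentially that of \cite[Appendix B]{BHS}.

\begin{lemma}\label{lem:descent}
For all large $L$, the composite $I^{\otimes m}\to\Sph\to\tau_{<L}\Sph$ is null for $m=\lfloor 2L/s\rfloor$.
\end{lemma}

\begin{proof}
Fix $p\leq s$ and let $I_p$ be the fiber of $\Sph_{(p)}\to BP\langle h\rangle$. The map $J\to\Sph_{(p)}$ factors through $I_p$. The spectrum $J$ is $0$--connective, and $I_p/J$ is $s$--connective. Put $a=a_p(L)$ and $u=a+\lceil L/s\rceil$. Give $I_p^{\otimes u}$ the product filtration, whose stage $Z_i$ is the colimit of the products in which at least $i$ factors are replaced by $J$. Then $Z_i/Z_{i+1}$ is a sum of copies of $J^{\otimes i}\otimes(I_p/J)^{\otimes(u-i)}$, so $I_p^{\otimes u}/Z_a$ is $L$--connective.

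This filtration maps to the $u$--fold smash power of the $BP$--based Adams tower $\Sph_{(p)}\leftarrow J\leftarrow J^{\otimes2}\leftarrow\cdots$. A smash product of Adams towers is again an Adams tower, so $Z_a\to\Sph_{(p)}$ factors through $J^{\otimes a}$. By Theorem~\ref{thm:HS} the map $I_p^{\otimes u}\to\tau_{<L}\Sph_{(p)}$ therefore factors through $I_p^{\otimes u}/Z_a$, and so is null. The same conclusion holds for the factor $H\Z[1/s!]$, with $u=\lceil L/s\rceil$. Indeed, the fiber of $\Sph[1/s!]\to H\Z[1/s!]$ is $s$--connective, since $p$--torsion first appears in $\pi_*\Sph$ in degree $2p-3$.

Thus for some $u=L/s+o(L)$ the map from $I^{\otimes u}$ to the middle term of the cofiber sequence
\[
\tau_{<L}\Sph\longrightarrow\tau_{<L}\Sph[1/s!]\times\prod_{p\leq s}\tau_{<L}\Sph_{(p)}\longrightarrow D
\]
is null. So $I^{\otimes u}\to\tau_{<L}\Sph$ factors through $\Sigma^{-1}D$. The spectrum $D$ is a finite sum of copies of $H\Q$, hence an $E$--module. Any map $I^{\otimes u}\to\Sigma^{-1}D$ therefore extends over $E\otimes I^{\otimes u}$ and vanishes on $I^{\otimes(u+1)}$. Finally, $u+1\leq m$ for large $L$.
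\end{proof}

\begin{lemma}\label{lem:syzygy}
For every $L$ there is a $(-L)$--connective spectrum $G$ of finite type such that $E\otimes Y\in\langle G\rangle_{2h+4}$ for every countable $(-L)$--connective spectrum $Y$.
\end{lemma}

\begin{proof}
Let $E'$ be one of the factors of $E$. The graded ring $\pi_*E'$ has global dimension at most $h+1$, and its bounded below projective modules are free. So $\pi_*(E'\otimes Y)$ has a resolution of length $h+1$ by countably generated free modules with generators in degrees at least $-L$. Realizing it by free $E'$--modules gives a filtration of $E'\otimes Y$ with $h+2$ layers, each a countable sum of spectra $\Sigma^iE'$ with $i\geq-L$.

Now $E'$ is a localization of a $0$--connective spectrum $E''$ of finite type, as one sees by clearing denominators in the attaching maps of its cells. So $E'$ is the smash product of $E''$ with a Moore spectrum having countably many cells, in dimensions $0$ and $1$. Each layer above is thus an extension of two countable sums of spectra $\Sigma^iE''$ with $i\geq-L$. Take $G$ to be the sum of the $\Sigma^iE''$ over all $i\geq-L$ and all factors of $E$.
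\end{proof}

\subsection{Trivializing the group action}

\begin{lemma}\label{lem:untwist}
Let $X$ be a countable $0$--connective module and put $k=\lfloor\sqrt L\rfloor$. There is a map $X\to X'$ that is an isomorphism on $\pi_i$ for $i<L$, and a filtration of $X'$ with $2k+2$ layers, such that for each layer $\Phi$ there is an equivalence of modules $E\otimes\Phi\simeq E\otimes Y$. Here $Y$ is a countable $0$--connective spectrum with trivial action.
\end{lemma}

\begin{proof}
Take two copies $\Gamma_0,\Gamma_1$ of $\Gamma$. Let $V_i$ and $V_i'$ be the standard representations of $\Gamma_i$ of dimensions $r$ and $1$. As a space with left and right actions, $\Gamma=\mathcal L(V_0,V_1)\times\mathcal L(V_0',V_1')$. If we let $\Gamma_0$ act on $X$, then the $\Gamma_1$--spectrum
\[
\big(\Sigma^\infty_+\mathcal L(V_0,V_1)\otimes\Sigma^\infty_+\mathcal L(V_0',V_1')\otimes X\big)_{h\Gamma_0}
\]
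is just $X$ again. Define $X'$ by replacing the first factor with the stage $Y_{\min(k,r)}$ of the tower in Theorem~\ref{thm:ullman}. The fiber of $X\to X'$ is $(k+1)^2$--connective, and $(k+1)^2>L$.

The first factor now has at most $k+1$ layers, and Theorem~\ref{thm:ullman} gives the second factor two. Each of the resulting layers of $X'$ has the form
\[
\Phi=\big(Q^{\zeta+\eta}\otimes X\big)_{h\Gamma_0}.
\]
Here $Q$ is a Grassmannian, $\zeta$ is a complex $\Gamma_0\times\Gamma_1$--bundle over it, $\eta$ is a virtual bundle, and $\Gamma_1$ acts trivially on both $Q$ and $\eta$. The total rank of $\zeta+\eta$ is non-negative.

In parametrized terms, $\Phi$ is the pushforward of $S^\zeta\otimes S^\eta\otimes X$ along the projection $Q_{h\Gamma_0}\times B\Gamma_1\to B\Gamma_1$. The factor $S^\eta\otimes X$ is pulled back from $Q_{h\Gamma_0}$. A Thom class for $\zeta$ identifies $E\otimes S^\zeta$ with the constant family $\Sigma^{z}E$, where $z$ is the real rank of $\zeta$. Hence $E\otimes\Phi$ is the constant family $E\otimes Y$ with $Y=\Sigma^z(Q^\eta\otimes X)_{h\Gamma_0}$.
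\end{proof}

\begin{remark}\label{rem:real}
This is where the unitary group matters. For the orthogonal group the analogue of $\zeta$ is a real bundle, which need not be $E$--orientable.
\end{remark}

\subsection{Constructing the resolutions}
Our geometric moves will realize cofibers but not retracts, so we need to remove the latter.

\begin{lemma}\label{lem:retract}
Let $G$ be a $(-L)$--connective module of finite type and let $g_0\geq1$. There is a list of $2g_0$ finite modules, with cells in dimensions between $-L$ and $L$, with the following property. If $X\to\tau_{<L}X$ factors through a member of $\langle G\rangle_{g_0}$, then there is a map $A\to X$ that is an isomorphism on $\pi_i$ for $i<L$, with $A$ built from the list.
\end{lemma}

\begin{proof}
First note that if $Z$ is built from a list of cell modules, then there is a map $Z'\to Z$ with $(L+1)$--connective cofiber, where $Z'$ is built from their $L$--skeleta. Indeed, once this is done for one stage of the filtration, the attaching map of the $L$--skeleton of the next layer lifts for dimensional reasons. Every map from $Z'$ to an $(L+1)$--connective module is null. In particular, maps $Z'\to\tau_{<L}X$ lift to $X$, and maps $Z'\to Z$ lift to $Z'$.

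We may assume that the factorization is $X\to Z\to\tau_{<L}X$ with $Z$ itself built from $(G,\dots,G)$. Let $G'$ be the $L$--skeleton of $G$, and form $Z'$ as above. Lift $\rho\colon Z'\to\tau_{<L}X$ to $X$, and lift the composite $Z'\to X\to Z$ to a map $e\colon Z'\to Z'$. Then $\rho e\simeq\rho$. For $i<L$ the map $e$ induces an idempotent of $\pi_iZ'$, and $\rho$ takes its image isomorphically to $\pi_iX$.

So the mapping telescope of $e$ has a map to $\tau_{<L}X$ that is an isomorphism on $\pi_i$ for $i<L$. The telescope is the cofiber of a self-map of a countable sum of copies of $Z'$. It is therefore built from the list consisting of $g_0$ copies of $G'$ followed by $g_0$ copies of $\Sigma G'$. Pass to $L$--skeleta once more to obtain $A$, and lift $A\to\tau_{<L}X$ to $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Choose $h$ with $8(h+2)/2^h<\epsilon$. Take $L$ large, and let $m\leq L$, $k$, $G$, and $X'$ be as in Lemmas~\ref{lem:descent}--\ref{lem:untwist}. By Lemma~\ref{lem:descent} there are maps
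\[
X\longrightarrow X'\otimes(\Sph/I^{\otimes m})\longrightarrow X'\otimes\tau_{<L}\Sph
\]
whose composite is an isomorphism on $\pi_i$ for $i<L$. So $X\to\tau_{<L}X$ factors through the middle term.

The spectrum $\Sph/I^{\otimes m}$ has a filtration with the $m$ layers $E\otimes I^{\otimes i}$, for $0\leq i<m$. Filter the middle term by total degree. The numbers of layers then add rather than multiply: there are $2k+m+1$ of them, each a finite sum of modules $\Phi\otimes E\otimes I^{\otimes i}$. By Lemma~\ref{lem:untwist} each layer is $E\otimes Y$ for a countable $(-L)$--connective spectrum $Y$ with trivial action. By Lemma~\ref{lem:syzygy} the middle term lies in $\langle G\rangle_{g_0}$, with $g_0=(2k+m+1)(2h+4)$.

Lemma~\ref{lem:retract} now gives the required list, with
\[
g=2g_0\leq 4(h+2)\Big(2\sqrt L+\frac{2L}{2^h}+1\Big).
\]
This is at most $\epsilon L$ for large $L$, and neither $h$ nor $L$ depends on $r$.
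\end{proof}

\section{Topological embeddings}

We now turn the resolutions of the last section into manifolds and prove Theorem~\ref{thm:top}.

A \emph{$B$--structure} on a manifold $N$ is a lift $\ell\colon N\to B$ of the classifying map of its stable tangent bundle through $B\to BU(r)\to BO$. It determines a stable complex structure and a class in $H^2(N;\Z)$, and every such pair arises when $\dim N\leq 2r$. A \emph{$B$--embedding} is an embedding with framed normal bundle that induces the given $B$--structure, up to homotopy. Compositions and isotopies of $B$--embeddings are $B$--embeddings.

\subsection{Attaching infinitely many handlebodies}

\begin{proposition}\label{prop:move}
Let $L\geq10$, and suppose
\[
t\geq5L,\qquad d\geq t+4L,\qquad 2c\geq t+2L.
\]
Let $N$ be a non-compact $d$--dimensional $B$--manifold without boundary such that $F(N)$ is $c$--connected and $\pi_iN$ is finitely generated for $i<t-L$. Let $G$ be a finite module with cells in dimensions between $t-L$ and $t+L$.

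Then there is a subgroup $\Lambda\subset[G,X(N)]$, with finitely generated quotient, that has the following property. For every countable family of elements of $\Lambda$ there is a $B$--embedding of $N$ in a non-compact $(d+6)$--dimensional $B$--manifold $N'$ without boundary such that $X(N')$ is equivalent to the cofiber of the corresponding map $\bigoplus G\to X(N)$. Moreover, $F(N')$ is $\min(c,t-L)$--connected.
\end{proposition}

\begin{proof}
Put $q=t+L-3$. The proof has four steps.

\smallskip
{\bf Step 1 (realize $G$ by a complex):} Let $P$ be the $(2L+2)$--skeleton of $B$ in the Schubert cell structure. It is finite and simply connected. Since $c\geq 2L+2$, the inclusion $P\to B$ lifts to a map $P\to N$.

We construct a finite complex $K\supset P$ with a retraction $K\to P$, which makes $K$ a space over $B$, such that
\[
\overline K:=X(K)/X(P)\simeq\Sigma^{-3}G.
\]
There will be one cell of $K\setminus P$ for each cell of $\Sigma^{-3}G$, so their dimensions lie between $t-L-3$ and $q$. Suppose some of the cells have been attached, and let $K_*$ be the homotopy fiber of the retraction. It is $(t-L-4)$--connected, and
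\[
\overline K\simeq\Sph[\Gamma]\otimes_{\Sph[\Omega P]}\Sigma^\infty K_*.
\]
For $i<q$ both maps in $\pi_iK_*\to\pi_i\Sigma^\infty K_*\to\pi_i\overline K$ are onto. The first is onto by Freudenthal's theorem, as $t\geq 3L+3$. The second is onto because $\Omega P\to\Gamma$ is $(2L+1)$--connected. So the next attaching map is represented by a sphere in $K_*$. Attach a cell along it and extend the retraction.

\smallskip
{\bf Step 2 (thicken the complex):} By Theorem~\ref{thm:wall}, the map $P\to N$ gives a thickening $R\subset N$ of $P$. The retraction $K\to P\simeq R$ is $(t-L-3)$--connected, and $2q-d+1\leq t-L-3$. So Theorem~\ref{thm:wall} gives a thickening $H\subset R$ of $K$. A third application, to $P\subset K\simeq H$, gives a thickening $H_0\subset\operatorname{int}H$ of $P$. The pair $(H,H_0)$ with its inclusion in $N$ is equivalent to the pair $(K,P)$ with the map $K\to P\to N$. Both $H$ and $H_0$ have handles of index at most $q$.

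\smallskip
{\bf Step 3 (define the subgroup):} Let $\mathcal E(H)$ be the space of embeddings $e\colon H\to N$ together with a path of $B$--structures from $e^*\ell$ to $\ell|_H$. Let $\mathcal M(H)$ be the space of maps $e\colon H\to N$ together with a homotopy from $\ell\circ e$ to $\ell|_H$. Both are based at the inclusion, and there is a forgetful map $\mathcal E(H)\to\mathcal M(H)$.

The homotopy fibers of $\mathcal E(H)\to\Emb(H,N)$ and $\mathcal M(H)\to\Map(H,N)$ are loop spaces of section spaces over $H$, with fibers $O/U(r)\times BU(1)$ and $B$. Their homotopy groups are finitely generated. Since $2q-d+6<t-L$, Lemma~\ref{lem:calculus} shows that $\mathcal E(H)\to\mathcal M(H)$ is an almost isomorphism on $\pi_3$ and $\pi_4$. The same holds for $H_0$.

Let $\mathcal E$ and $\mathcal M$ be the fibers of the restriction maps $\mathcal E(H)\to\mathcal E(H_0)$ and $\mathcal M(H)\to\mathcal M(H_0)$, which are fibrations. By the five lemma modulo finitely generated groups, $\pi_3\mathcal E\to\pi_3\mathcal M$ is an almost isomorphism.

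Now $\mathcal M$ is equivalent to the space of sections over $K$, fixed on $P$, of the pullback of the fibration $N\to B$. Its fiber is $F(N)$, and it has a preferred section. Fiberwise stabilization maps $\mathcal M$ to the corresponding space of sections with fiber $\Omega^\infty\Sigma^\infty F(N)$, which is the space of module maps $\overline K\to X(N)$. By Freudenthal's theorem this map is $(2c+1-q)$--connected, and $2c+1-q\geq4$. Hence
\[
\pi_3\mathcal M\cong[\Sigma^3\overline K,X(N)]=[G,X(N)].
\]
Let $\Lambda$ be the image of $\pi_3\mathcal E$. It has finitely generated quotient.

\smallskip
{\bf Step 4 (attach the handlebodies):} Represent the $j$th element of the given family by a smooth family of embeddings $e^j_y\colon H\to N$, for $y\in S^3$, with paths of $B$--structures, all constant on $H_0$. For each $j$, attach $H\times[2j,2j+1]\times D^4$ to $N\times\R\times D^4$ along the embedding
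\[
H\times[2j,2j+1]\times S^3\to N\times\R\times S^3,\qquad (x,u,y)\mapsto(e^j_y(x),u,y).
\]
The attaching regions are disjoint and locally finite because they lie at different heights. Let $N_1$ be the interior of the result. It submerses onto $S^4=D^4\cup D^4$. The paths of $B$--structures give a $B$--structure on the vertical tangent bundle. Together with the stable framing of $S^4$ as the boundary of $D^5$, this gives a $B$--structure on $N_1$.

Since the families are constant on $H_0$, the manifold $N_1$ contains the products
\[
H_0\times[2j+\tfrac13,2j+\tfrac23]\times S^4
\]
with their product $B$--structures. Attach $H_0\times[2j+\frac13,2j+\frac23]\times D^5$ to $N_1\times[0,1]$ along the copy of this product in $N_1\times\{1\}$, for each $j$. The $B$--structure extends, and we let $N'$ be the interior. It has dimension $d+6$ and contains a $B$--embedded copy of $N$.

As a space over $B$, the manifold $N'$ is equivalent to $N$ with a copy of $K\times D^4$ attached along $K\times S^3\cup P\times D^4$ for each $j$. The retraction $K\to P$ gives splittings
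\[
X(K\times S^3\cup P\times D^4)\simeq X(K)\oplus\Sigma^3\overline K,\qquad X(K\times D^4)\simeq X(K),
\]
under which the inclusion is the projection. The $j$th attaching map restricts on $\Sigma^3\overline K=G$ to the $j$th element of our family. This identifies $X(N')$ with the stated cofiber. Finally, all the attached cells have dimension at least $t-L+1$, which gives the connectivity of $F(N')$.
\end{proof}

\subsection{Embedding all stably complex $n$--manifolds}
We start with a non-compact target.

\begin{lemma}\label{lem:start}
Suppose $d\geq n+2$ and $4\leq 2c+2\leq d$. There is a non-compact $d$--dimensional $B$--manifold $N$ without boundary such that $F(N)$ is $c$--connected and every closed $n$--dimensional $B$--manifold $B$--embeds in $N$.
\end{lemma}

\begin{proof}
Up to diffeomorphism and homotopy of structures there are countably many closed $n$--dimensional $B$--manifolds $M_1,M_2,\dots$. Put $Y_i=M_i\times S^{d-n-1}$. We construct compact $B$--cobordisms $\emptyset=V_0\subset V_1\subset\cdots$, where $V_i$ has lower boundary $Y_1\sqcup\dots\sqcup Y_i$ and handles of index at most $c+1$.

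To obtain $V_i$, add a collar to the upper boundary of $V_{i-1}\sqcup(Y_i\times[0,1])$, and attach finitely many handles of index at most $c+1$ to it so that the map to $B$ becomes $(c+1)$--connected. This is surgery below the middle dimension, as in \cite{Kreck}. The dual handles have index at least $d-c-1>c$, so at every stage a sphere of dimension at most $c$ can be pushed into the upper boundary. There it can be embedded by general position, and framed using its null-homotopy in $B$. Let $N$ be the interior of $\bigcup V_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Apply Proposition~\ref{prop:short} with $\epsilon/6$ to obtain $L$ and $g$. Given $n$, take $r=n$, and let $G_1,\dots,G_g$ be the corresponding list. Put
\[
d_0=n+12L,\qquad t_0=\lfloor d_0/2\rfloor,\qquad c=t_0-L-1.
\]
Call a non-compact $B$--manifold $N$ without boundary \emph{admissible} if $\dim N\geq d_0$, the space $F(N)$ is $c$--connected, and every closed $n$--dimensional $B$--manifold $B$--embeds in $N$. Lemma~\ref{lem:start} gives an admissible $N$ of dimension $d_0$ for which $F(N)$ is $(t_0-1)$--connected. In particular $\pi_iN$ is finitely generated for $i<t_0$.

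\smallskip
{\bf Step 1 (gain $L$ degrees in $g$ moves):} Suppose $t_0\leq t\leq n+1$, and $N$ is admissible with $\pi_iN$ finitely generated for $i<t$. We claim there is an admissible manifold of dimension $\dim N+6g$ whose homotopy groups are finitely generated in degrees less than $t+L$. Notice that the three inequalities in Proposition~\ref{prop:move} hold for $t$, $c$, and any $d\geq d_0$, and that $t-L>c$.

Apply Proposition~\ref{prop:short} to $\Sigma^{-t}\tau_{\geq t}X(N)$. We obtain a map $\phi\colon A\to X(N)$, with $A$ built from $(\Sigma^tG_1,\dots,\Sigma^tG_g)$, whose cofiber agrees with $\tau_{<t}X(N)$ in degrees less than $t+L$. So the following statement holds for $j=0$.
\begin{itemize}
\item[$(*_j)$] There are an admissible $N$, with $\pi_iN$ finitely generated for $i<t-L$, and maps
\[
A_j\to A_{j+1}\to\dots\to A_g\xrightarrow{\ \phi\ }X(N).
\]
The module $A_j$ is finite, $A_i/A_{i-1}$ is a countable sum of copies of $\Sigma^tG_i$ for $i>j$, and the cofiber of $\phi$ has finitely generated homotopy groups in degrees less than $t+L$.
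\end{itemize}

We pass from $(*_j)$ to $(*_{j+1})$ at the cost of six dimensions. Put $G=\Sigma^tG_{j+1}$, and let $\Lambda$ be the subgroup from Proposition~\ref{prop:move}. Let $\iota_1,\iota_2,\dots\colon G\to A_{j+1}/A_j$ be the inclusions of the summands. Their boundaries lie in the finitely generated group $[G,\Sigma A_j]$, so they all lie in the span of the first $m_1$ boundaries, for some $m_1$. For $i>m_1$ we can therefore subtract from $\iota_i$ an integer combination of $\iota_1,\dots,\iota_{m_1}$ so that the result lifts to a map $\sigma_i\colon G\to A_{j+1}$.

Next consider the images of the $\sigma_i$ in the finitely generated group $[G,X(N)]/\Lambda$. In the same way there is an $m_2\geq m_1$ such that, for $i>m_2$, we can subtract from $\sigma_i$ a combination of $\sigma_{m_1+1},\dots,\sigma_{m_2}$ to get a map $\sigma_i'$ whose image in $[G,X(N)]$ lies in $\Lambda$.

The $\sigma_i'$ define a map $S=\bigoplus_{i>m_2}G\to A_{j+1}$. Each $\sigma_i'$ projects to $\iota_i$ plus a combination of $\iota_1,\dots,\iota_{m_2}$. Hence $A_{j+1}/S$ is made from $A_j$ and $m_2$ copies of $G$, so it is finite. Proposition~\ref{prop:move} gives an admissible $N'$ with $X(N')\simeq X(N)/S$. As $S$ is $(t-L)$--connective, $\pi_iN'$ is finitely generated for $i<t-L$. The maps
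\[
A_{j+1}/S\to\dots\to A_g/S\to X(N)/S
\]
have the same cofibers as before, so they establish $(*_{j+1})$.

In $(*_g)$ the module $A_g$ is finite. So $X(N)$, and hence $N$, has finitely generated homotopy groups in degrees less than $t+L$. This proves the claim.

\smallskip
{\bf Step 2 (pass to a compact piece):} Applying Step 1 at most $n/L+1$ times gives an admissible $N$ with $\pi_iN$ finitely generated for $i\leq n+1$. Its dimension $d$ satisfies
\[
n+12L\leq d\leq d_0+6g\,(n/L+1)\leq(1+\epsilon)n+(12+\epsilon)L.
\]
Since $N$ is simply connected, it receives an $(n+1)$--connected map from a finite simply connected complex of dimension at most $n+1$. By Theorem~\ref{thm:wall} this complex has a thickening $W_0\subset N$, and the pair $(N,\operatorname{int}W_0)$ is $(n+1)$--connected. Every closed $n$--dimensional $B$--manifold $B$--embeds in $N$, and by Theorem~\ref{thm:engulf} the embedding can be isotoped into $\operatorname{int}W_0$. The $B$--structure on $W_0$ provides the stable complex structure and the class $a$.
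\end{proof}

\section{Contact embeddings}

We first prove the restriction on Stein fillable targets, and then deduce Theorems~\ref{thm:contact} and~\ref{thm:symp} from Theorem~\ref{thm:top}.

\subsection{An obstruction for Stein fillable targets}
The argument uses Chern classes in the manner of \cite{Kasuya,EL}.

\begin{proof}[Proof of Proposition~\ref{prop:stein}]
We may assume $n\geq3$. Choose an odd $j$ with $n-3\leq2j\leq n-1$. As $\widetilde{KO}(S^{2j})$ is finite, there is a complex bundle on $S^{2j}$ with $c_j\neq0$ whose underlying real bundle is stably trivial. It defines a stable complex structure on $M=S^{2j}\times S^{n-2j}$. By Section~\ref{sec:h} and Theorem~\ref{thm:BEM}, there is a contact structure $\xi$ on $M$ with $c_j(\xi)\neq0$.

Suppose $(M,\xi)$ contact embeds in $(W,\xi')$ with codimension $k$. If $k\geq2j$ we are done. Otherwise the complex normal bundle has total Chern class $1$, since $M$ has no even degree cohomology strictly between $0$ and $2j$. Thus $c_j(\xi')$ restricts to $c_j(\xi)$ and is non-zero. It is the restriction of a Chern class of the Stein filling, which has the homotopy type of a complex of dimension at most $(n+k+1)/2$. So $k\geq4j-n-1\geq n-7$.
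\end{proof}

\subsection{Contact embeddings in a fixed closed manifold}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Take $W_0$ from Theorem~\ref{thm:top}. Let $W=\partial(W_0\times D^j)$, where $j\in\{1,2\}$ is chosen to make $\dim W$ odd. Then $W$ is closed and stably complex, and $\dim W\leq\dim W_0+1$. It contains $W_0$ with framed normal bundle, compatibly with the stable complex structures. By Section~\ref{sec:h} and Theorem~\ref{thm:BEM}, some contact structure $\xi'$ on $W$ induces its stable complex structure. We show that any such $\xi'$ works.

A closed contact $n$--manifold $(M,\xi)$ is stably complex through the splitting $TM=\xi\oplus\R$. Theorem~\ref{thm:top} gives an embedding $f\colon M\to W$ with $f^*TW=TM\oplus\R^k$, where $k\geq4$ is even. The two almost contact structures $\xi\oplus\C^{k/2}$ and $f^*\xi'$ on this bundle are stably homotopic. Since $n<\dim W$, they are homotopic by Section~\ref{sec:h}.

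Cover the homotopy by a path of automorphisms of $f^*TW$ starting at the identity. Composing this path with $df$ gives a homotopy of injective bundle maps as required in Theorem~\ref{thm:gromov}(1). Thus $f$ is isotopic to a contact embedding, and its normal bundle is trivial.
\end{proof}

\subsection{Symplectic embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:symp}]
Let $W$ be whichever of $W_0$ and $W_0\times[0,1]$ has even dimension. It has the homotopy type of a complex of dimension at most $\dim W-3$, so its stable complex structure comes from an almost complex structure. Attach an open collar to $W$. Gromov's $h$--principle for open manifolds \cite[10.2.2]{EM} gives a symplectic form in the cohomology class $a$ and in the homotopy class of this almost complex structure. Let $\omega_W$ be its restriction to $W$.

Given a closed integral symplectic $n$--manifold $(M,\omega)$, apply Theorem~\ref{thm:top} with $b$ an integral lift of $[\omega]$. We get an embedding $f\colon M\to\operatorname{int}W$ of codimension $k\geq4$ with $f^*[\omega_W]=[\omega]$. The complex structures $TM\oplus\C^{k/2}$ and $f^*TW$ are stably homotopic, and hence homotopic. As in the previous proof, Theorem~\ref{thm:gromov}(2) shows that $f$ is isotopic to a symplectic embedding.
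\end{proof}

\end{document}
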